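\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Statement}[Theorem]{Statement}
\DeclareMathOperator{\Div}{div}
\newcommand{\ain}{a_{\mathrm{in}}}
\newcommand{\aout}{a_{\mathrm{out}}}

\title{On the depth of polycycles of polynomial vector fields and the size of limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no elementary function of the degree and the coefficients bounds the size of the limit cycles of a planar polynomial vector field with integer coefficients. In degree $n$ the size can be a tower of at least $(n-18)^2/36$ exponentials of the largest coefficient. The reason is that polycycles in degree $n$ can have depth of order $n^2$, which is the largest possible order. We also obtain bifurcation curves that are flat at any prescribed level, and a planar quintic system whose global solutions outgrow every iterated exponential.
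\end{abstract}

\section{Introduction}

Dulac's problem \cite{Dulac} asks whether a polynomial vector field in the plane has finitely many limit cycles. The essential case is that of cycles close to a polycycle whose vertices are hyperbolic or semi-hyperbolic. Here we study a quantitative companion of this problem: given a vector field with integer coefficients, how far does one have to look in order to see all of its limit cycles?

\subsection{Levels of flatness}

Passing a hyperbolic saddle raises the distance from an orbit to the polycycle to a fixed power. Passing a semi-hyperbolic saddle replaces a distance $z$ by roughly $e^{-1/z^r}$, or does the inverse. A succession of such passages produces iterated exponentials. The greatest excess of exponential over logarithmic passages along a stretch of the polycycle is its \emph{depth}, see \cite{YeungLevels}. We write
\[\exp_0(t)=t,\qquad \exp_{j+1}(t)=e^{\exp_j(t)}.\]

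Depth is the main difficulty in the work of Ilyashenko \cite{Ily91} and \'Ecalle \cite{Ecalle}, where each further unit of depth calls for a further level of asymptotics. The examples that show the need for these levels, from Ilyashenko's flat return map \cite{Ily85} to those of Yeung \cite{Yeung}, are made by gluing charts into an abstract analytic surface. They leave open how much of the hierarchy is visible in the polynomial problem.

\subsection{Current state}

Ilyashenko \cite{Ily85} proved non-accumulation for hyperbolic polycycles. Yeung \cite{Yeung} found a gap in the general proof of \cite{Ily91}, and in \cite{YeungLevels} developed a framework for polycycles with convergent normalizations. The recent preprint \cite{OpenAI} announces that the number of limit cycles is bounded in terms of the degree. In the other direction, Lundberg \cite{Lundberg} constructs order $n^4$ limit cycles in degree $n$. We use none of these results.

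Explicit estimates of the size of limit cycles are known for special classes. For Li\'enard equations of odd degree such an estimate is a step in the bound of Ilyashenko and Panov \cite{IP} on the number of cycles. Shi's quadratic example \cite{Shi} shows that widely separated scales appear in practice. We know of no earlier result excluding a general estimate by a fixed number of exponentials.

We should say plainly what is not done here. We do not repair the proof in \cite{Ily91}, and we give no bound on the \emph{number} of limit cycles. We also do not decide whether a single polynomial field can have a return map that differs from the identity by a nonzero flat term. What we show is that every level occurs for polynomial fields, and that it has a measurable effect on their limit cycles.

\section{Goals}

Throughout, $m\geq1$ is an integer and $k=2m(2m+1)$.

\begin{Statement}\label{StSize}
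There are polynomial vector fields $U,V$ with integer coefficients and degree at most $12m+7$ such that, for every sufficiently large $\mu$, the field $\mu U+V$ has a hyperbolic attracting limit cycle of diameter at least $\exp_k(\mu)$.
\end{Statement}

Let $R(n,B)$ be the supremum of the diameters of limit cycles of fields of degree at most $n$ whose coefficients are integers of modulus at most $B$.

\begin{Corollary}\label{Cor}
For $n\geq19$ and all $B$ large enough in terms of $n$,
\[R(n,B)\geq\exp_{\lceil (n-18)^2/36\rceil}(B).\]
In particular there is no $h$ such that $R(n,B)\leq\exp_h(n+B)$ for all $n$ and $B$.
\end{Corollary}

The same levels appear in parameter space.

\begin{Statement}\label{StFlat}
There are fields $X,Y,Z$ with rational coefficients and degree at most $12m+6$, a one-sided neighbourhood $A$ of a polycycle of $X$, and $\varepsilon_0>0$, such that for $0<\varepsilon\leq\varepsilon_0$ the field $X+\varepsilon Y+\lambda Z$
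\begin{enumerate}
\item has a hyperbolic limit cycle in $A$ for all sufficiently small $\lambda\geq0$;
\item has no closed orbit in $A$ if $1/\exp_k(1/\varepsilon)<\lambda\leq\varepsilon_0$.
\end{enumerate}
\end{Statement}

So in the positive quadrant of this linear family the limit cycle exists only in a cusp of width at most $1/\exp_k(1/\varepsilon)$. Both statements rest on the following realization result.

\begin{Statement}\label{StWords}
Prescribe a cyclic sequence of $k+2$ corners, each of exponential type, of logarithmic type, or hyperbolic with a given positive rational ratio of eigenvalues. Then some field with rational coefficients and degree at most $12m+6$ has a polycycle with exactly this sequence of corners.
\end{Statement}

\begin{Remark}
A field of degree $n$ has at most $n^2$ isolated elementary equilibria, each with at most four hyperbolic sectors. A polycycle in the plane with such vertices therefore has depth at most $4n^2$. By Statement \ref{StWords}, the order $n^2$ is attained, even with equally many exponential and logarithmic corners.
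\end{Remark}

Finally, an orbit that spirals towards a polycycle can pass one exponential corner infinitely often. This gives the following.

\begin{Statement}\label{StGrowth}
There are a planar system of degree five with integer coefficients, a nonempty open set of initial conditions, and $c>0$, such that the corresponding solutions $z(t)$ exist for all $t\geq0$ and satisfy
\[\max_{0\leq s\leq t}|z(s)|\geq\exp_{\lfloor ct\rfloor}(1)\]
for all large $t$.
\end{Statement}

Borel \cite{Borel} expected global solutions of algebraic differential equations to be bounded by a fixed iterated exponential. The classical counterexamples \cite{BBV} use two frequencies whose ratio is a specially chosen irrational number. Statement \ref{StGrowth} needs only an autonomous planar system with rational data.

The article is organized as follows.
\begin{enumerate}
\item Section \ref{SecPolygon} turns the boundary of an algebraic polygon into a polycycle and estimates the passage through its corners.
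\item Section \ref{SecComb} constructs a polygon with $k+2$ corners in degree $O(m)$ and proves Statement \ref{StWords}.
\item Section \ref{SecUnfold} unfolds the polycycle and proves Statements \ref{StFlat} and \ref{StSize}.
\item Section \ref{SecGrowth} proves Statement \ref{StGrowth}.
\end{enumerate}
The letters $c,C$ denote positive constants that may change from line to line. They depend on the polygon and on the boxes chosen below, but never on $\varepsilon$, $\lambda$ or the orbit.

\section{Polygons and their corners}\label{SecPolygon}

Put $\{f,g\}=f_xg_y-f_yg_x$ and $H_f=(-f_y,f_x)$, so that $H_f(g)=\{f,g\}$.

\begin{Definition}
Let $F_0,\dots,F_r$ be real polynomials with product $F$. We call
\[D=\{F_0\geq0,\dots,F_r\geq0\}\]
a polygon if it is a closed topological disc and, at each of its points, at most two of the $F_i$ vanish, and those that vanish have independent differentials. The points where two vanish are the corners, and we require that there be at least two. The remaining arcs of $\partial D$ are the edges. The interior of $D$ is $\Omega=D\cap\{F>0\}$.
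\end{Definition}

Let $a_0,\dots,a_r$ be polynomials that are nonnegative on $D$ and positive away from the corners, and let $M\geq0$. We consider
\begin{equation}\label{EqX}
X=\sum_i a_i\frac{F}{F_i}H_{F_i}-MF\nabla F.
\end{equation}
This is the classical form of a field with prescribed invariant curves, see \cite{CLPZ}. On an edge contained in $F_i=0$ only the term with $a_i$ survives. Hence every edge is a regular orbit, traversed clockwise, and $\partial D$ is a polycycle.

At a corner $p$, let $v$ be the $F_i$ that vanishes on the incoming edge and $u$ the one that vanishes on the outgoing edge. Let $\ain$ and $\aout$ be the coefficients $a_i$ attached to $v$ and $u$ respectively. Write $F=uvG$ and $\kappa=G\{u,v\}$. Since $u$ decreases along $H_v$ at $p$, we have $\kappa(p)>0$. In the coordinates $(u,v)$, formula \eqref{EqX} gives
\begin{equation}\label{EqCorner}
\dot u=u(-\kappa\ain+v\alpha),\qquad \dot v=v(\kappa\aout+u\beta),
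\end{equation}
with $\alpha,\beta$ analytic. The eigenvalues at $p$ are $-\kappa\ain(p)$ and $\kappa\aout(p)$.

If both are nonzero, the corner is \emph{hyperbolic}. It is of \emph{exponential type} if $\ain(p)>0$ and
\[c(u^2+v^2)\leq\aout\leq C(u^2+v^2)\]
near $p$. It is then an isolated semi-hyperbolic saddle, which the polycycle leaves along the center manifold. Exchanging $\ain$ and $\aout$ defines \emph{logarithmic type}.

\begin{Lemma}\label{LemK}
We have $X(F)=KF$, where
\[K=\sum_i a_i\{F_i,F/F_i\}-M|\nabla F|^2.\]
If $\aout(p)<\ain(p)$ at every corner $p$, then $\Div X<0$ at every corner, and $K<0$ on $\partial D$ for all large $M$.
\end{Lemma}

\begin{proof}
The formula follows from $\{F_i,F\}=F_i\{F_i,F/F_i\}$. By \eqref{EqCorner}, both $K(p)$ and $\Div X(p)$ equal $\kappa(\aout-\ain)(p)<0$. Since $\nabla F(p)=0$, the sum in the formula for $K$ is negative near the corners. On the remaining compact part of $\partial D$, the quantity $|\nabla F|$ is bounded below by a positive constant.
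\end{proof}

For small $\delta>0$ we surround each corner by the \emph{box} $0\leq u,v\leq\delta$. Its side $u=\delta$ is the \emph{entrance}, and its side $v=\delta$ is the \emph{exit}. On the entrance $v$ is comparable to $F$, and on the exit $u$ is comparable to $F$.

By \eqref{EqCorner}, in a small box at an exponential corner we have
\begin{equation}\label{EqUpper}
\dot u\leq-cu,\qquad \dot v\leq Cv(u+v^2),
\end{equation}
and
\begin{equation}\label{EqLower}
\dot v\geq v(cv^2-Cu).
\end{equation}
These inequalities replace normal forms in all that follows.

\begin{Lemma}\label{LemTime}
Consider an orbit in a box, with $u,v>0$, that satisfies \eqref{EqUpper}.
\begin{enumerate}
\item If it starts with $v=v_0$ small enough and reaches the exit at time $T$, then $T\geq c/v_0^2$.
\item If it also satisfies \eqref{EqLower}, then it reaches the exit in finite time, and $\int v^4\,dt\leq C$ over the passage.
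\end{enumerate}
\end{Lemma}

\begin{proof}
Put $I(t)=C\int_0^tu$, with $C$ as in \eqref{EqUpper} and \eqref{EqLower}. Since $u$ decays exponentially, $I$ is bounded by a constant.

For the first part let $w=ve^{-I}$, which is comparable to $v$. Then $\dot w\leq Cwv^2\leq C'w^3$, so the derivative of $w^{-2}$ is at least $-2C'$. We have $w(0)=v_0$, and $w(T)$ is bounded below by a positive constant. Hence $2C'T\geq v_0^{-2}-C''$.

For the second part let $w=ve^{I}$, which is again comparable to $v$. Now $\dot w\geq c'w^3$, so $w$ cannot remain bounded for all time. As $u$ decreases, the orbit leaves through the exit. Moreover $\int v^4\,dt\leq C\int w\dot w\,dt\leq C'$.
\end{proof}

Between the boxes nothing happens. Define the collar
\[A_\eta=\{z\in D: F(z)\leq\eta\}.\]

\begin{Lemma}\label{LemEdge}
Fix small boxes. There is $\tau>1$ such that the following holds if $\eta$ is small and $X'$ is sufficiently $C^1$-close to $X$ near $D$.
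\begin{enumerate}
\item At points of $A_\eta$, the field $X'$ crosses the entrances inwards and the exits outwards, transversally.
\item An orbit of $X'$ that remains in $A_\eta$, and starts outside the boxes or on an exit, reaches the entrance of the next box within time $\tau$. From an exit this takes time at least $1/\tau$.
\end{enumerate}
As $\eta\to0$, these orbit segments approach the corresponding arcs of $\partial D$ uniformly.
\end{Lemma}

\begin{proof}
The part of an edge between two boxes is a compact regular orbit arc of $X$, transversal to the two sides that it joins. Since $F>0$ on $\Omega$, the part of $A_\eta$ outside the boxes, together with its points on the entrances and exits, shrinks to the union of these arcs as $\eta\to0$. Now apply the flow box theorem and continuous dependence on the field.
\end{proof}

\section{A polygon with many corners}\label{SecComb}

A polygon cut out by $m$ lines has at most $m$ corners. To get order $m^2$ corners we use a comb with $m$ teeth and order $m$ corners on each tooth. Put
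\[P(x)=\prod_{i=1}^{2m+1}(i-x),\qquad Q(y)=-\prod_{j=1}^{2m}(y-j).\]
The critical points of $Q$ are positive local maxima and negative local minima. Let $q>0$ be the least modulus of a critical value. Choose a negative integer $x_0$ such that $\sigma=(2m)!/P(x_0)$ satisfies $2\sigma|P|<q$ on $[1,2m+1]$. Define
\[F_0=x-x_0,\qquad F_1=Q(y)+\sigma P(x),\qquad F_2=Q(y)+2\sigma P(x).\]

\begin{Lemma}\label{LemComb}
The set $D=\{F_0,F_1,F_2\geq0\}$ is a polygon. It has exactly one edge on the line $F_0=0$, with endpoints $(x_0,0)$ and $(x_0,2m+1)$. Its other corners are the $k$ points $(i,j)$ with integers $1\leq i\leq2m+1$ and $1\leq j\leq 2m$.
\end{Lemma}

\begin{proof}
We have $D=\{x\geq x_0,\ Q(y)\geq\varphi(x)\}$, where $\varphi=\max(-\sigma P,-2\sigma P)$. The function $\varphi$ increases from $-(2m)!$ to $0$ on $[x_0,1]$. It satisfies $|\varphi|<q$ on $[1,2m+1]$, and it increases from $0$ to $+\infty$ on $[2m+1,\infty)$. Since $Q(y)\to-\infty$ as $|y|\to\infty$, the set $D$ is compact.

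At a critical point of $F_1$ or $F_2$ we have $x\in(1,2m+1)$ and $|Q(y)|\geq q$, so neither function vanishes there. The common zeros of $F_1$ and $F_2$ are the $k$ points where $P=Q=0$. At these points $\{F_1,F_2\}=-\sigma P'Q'\neq0$.

On the line $x=x_0$ we have $F_2>F_1=Q(y)+(2m)!$. This last polynomial is positive exactly on $(0,2m+1)$, and it has simple zeros at the two endpoints. Thus $D$ is a compact surface with boundary, with the stated corners.

To see that $D$ is connected, move a point of $D$ vertically, increasing $Q$, to a local maximum of $Q$. There $Q\geq q$. By the description of $\varphi$, the point can then move to the left inside $D$ until it reaches the segment on $x=x_0$.

The complement of $D$ has no bounded component. Indeed, a point with $x<x_0$ escapes to the left. A point with $x\geq x_0$ and $Q(y)<\varphi(x)$ can move vertically, decreasing $Q$, either to infinity or to a local minimum of $Q$. There $Q\leq-q$, and the point escapes to the right without meeting $D$.

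A compact connected surface in the plane whose complement has no bounded component is a disc.
\end{proof}

\begin{proof}[Proof of Statement \ref{StWords}]
All corners lie in the grid
\[\Lambda=\{x_0,1,\dots,2m+1\}\times\{0,1,\dots,2m+1\}.\]
Let $S_1(x)$ and $S_2(y)$ be the monic polynomials of degree $2m+2$ that vanish on its two factors. For $p\in\Lambda$, let $L_p$ be the product Lagrange polynomial, of degree $4m+2$, which equals $1$ at $p$ and $0$ on the rest of $\Lambda$. Given rational numbers $w(p)\geq0$, put
\[a=S_1^2+S_2^2+\sum_{p\in\Lambda}w(p)L_p^2.\]
This polynomial has degree at most $8m+4$. It equals $w$ on $\Lambda$ and is positive elsewhere. Near each of its zeros it is comparable to the squared distance to that zero.

Choose $a_0,a_1,a_2$ of this form. At each corner prescribe $(\ain,\aout)$ to be
\begin{itemize}
\item $(1,0)$ for exponential type,
\item $(0,1)$ for logarithmic type,
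\item $(s,1)$ for a hyperbolic corner with ratio $s$.
\end{itemize}
Set all remaining values on $\Lambda$ equal to $1$. By \eqref{EqCorner}, the field \eqref{EqX} has the prescribed corners for any rational $M\geq0$. Since $\deg F=4m+3$, its degree is at most $(8m+4)+(4m+2)=12m+6$.
\end{proof}

\section{Unfolding the polycycle}\label{SecUnfold}

We keep the polygon of Lemma \ref{LemComb}. Number its corners $p_0,\dots,p_{k+1}$ clockwise, so that the edge on $F_0=0$ runs from $p_{k+1}$ to $p_0$. Let $B_j$ be the box at $p_j$.

Make $p_1,\dots,p_k$ of exponential type, and make $p_0$ and $p_{k+1}$ hyperbolic with $(\ain,\aout)=(2,1)$. Fix an integer $M$ for which Lemma \ref{LemK} gives $K<0$ on $\partial D$. This defines $X$. With $W=F_1F_2$, put
\[Y=W^2\,\partial_x,\qquad Z=-F_0^2\,|\nabla W|^2\,\nabla W.\]
These fields have degrees at most $8m+4$ and $12m+5$. The field $Y$ pushes the straight edge inwards, and $Z$ pushes the other edges outwards. A dot now denotes the derivative along $X+\varepsilon Y+\lambda Z$, where $\varepsilon,\lambda\geq0$ are small.

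\subsection{Inequalities along orbits}

Since $F=F_0W$, we have
\[\dot F=\big(K+\varepsilon WW_x-\lambda F_0|\nabla W|^2W_x\big)F+\varepsilon W^3-\lambda F_0^3|\nabla W|^4.\]
Hence there is $\rho>0$ such that, for small $\eta,\varepsilon,\lambda$,
\begin{equation}\label{EqF}
\dot F\leq-2\rho F+\varepsilon W^3-\lambda F_0^3|\nabla W|^4\qquad\text{on }A_\eta.
\end{equation}
Call a point of $A_\eta\cap\Omega$ \emph{safe} if $W^2\leq F_0$. At a safe point $W^3\leq F$, so for $\varepsilon\leq\rho$ we get
\begin{equation}\label{EqSafe}
\dot F\leq-\rho F-\lambda F_0^3|\nabla W|^4.
\end{equation}

At an exponential corner $W=uv$. Thus $Y(u)$ and $Y(v)$ are $O(u^2v^2)$, and
\[Z(v)=-F_0^2|\nabla W|^2\big(u|\nabla v|^2+v\,\nabla u\cdot\nabla v\big)\leq Cv(u^2+v^2).\]
The same bound holds with $u$ and $v$ exchanged. In small boxes, therefore, \eqref{EqUpper} holds uniformly in $\varepsilon$ and $\lambda$, and \eqref{EqLower} holds when $\lambda=0$.

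At the two hyperbolic corners, $Y$ and $Z$ are $O(u^2+v^2)$. In small boxes this gives
\begin{equation}\label{EqHyp}
\frac{d}{dt}(v-u)\geq c(u+v).
\end{equation}
If $\lambda=0$, we also have $\dot v\geq cv$ in these two boxes. Indeed, $Y(v)=W^2\geq0$ at $p_0$, while $Y(v)=O(v^2)$ at $p_{k+1}$.

Finally, by Lemma \ref{LemK}, the divergence is at most $-c$ in all boxes when $\delta,\varepsilon,\lambda$ are small.

We fix $\delta$ first, then $\eta$, and then the upper bound $\varepsilon_0$ for $\varepsilon$ and $\lambda$. We choose them so that all of the above holds and Lemma \ref{LemEdge} applies. We decrease $\eta$ and $\varepsilon_0$ a finite number of further times below. Put $A=A_\eta\cap\Omega$.

\subsection{Every closed orbit goes deep}

\begin{Lemma}\label{LemDeep}
Let $0<\varepsilon\leq\varepsilon_0$ and $0\leq\lambda\leq\varepsilon_0$, and put $E=\exp_k(1/\varepsilon)$. Suppose that $\gamma\subset A$ is a closed orbit. Then:
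\begin{enumerate}
\item $\gamma$ is a hyperbolic attracting limit cycle that passes through all boxes, and $F\leq C\varepsilon$ on $\gamma$;
\item $\lambda\leq1/E$;
\item $\gamma$ contains a point with $F_0\leq1/E^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
At a maximum of $F$ on $\gamma$, inequality \eqref{EqF} gives $2\rho F\leq\varepsilon W^3$. So $F\leq C\varepsilon$ on $\gamma$.

In each box either $u$ or $v-u$ is strictly monotone, by \eqref{EqUpper} and \eqref{EqHyp}. Hence $\gamma$ cannot stay in a box. By Lemma \ref{LemEdge}, it passes through the boxes in cyclic order, from entrance to exit.

In one turn $\gamma$ spends time at most $(k+2)\tau$ outside the boxes. By Lemma \ref{LemTime}, it spends time at least $c/\varepsilon^2$ in $B_1$. The integral of the divergence over $\gamma$ is therefore negative when $\varepsilon_0$ is small. This proves the first claim.

Consider the arc of $\gamma$ from the entrance of $B_1$ to the entrance of $B_{k+1}$. On this arc $F_0$ is bounded below by a positive constant, and $W=F/F_0\leq C\varepsilon$. So all its points are safe, and \eqref{EqSafe} applies.

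For $1\leq j\leq k$, let $f_j$ be the value of $F$ at the entrance of $B_j$. Let $f_{k+1}$ be its value at the exit of $B_k$. By Lemma \ref{LemTime}, the passage through $B_j$ takes time at least $c/f_j^2$. Together with \eqref{EqSafe} this yields
\[\frac1{f_1}\geq\frac1{C\varepsilon},\qquad \frac1{f_{j+1}}\geq\exp\Big(\frac{c}{f_j^2}\Big)\quad(1\leq j\leq k).\]
For small $\varepsilon$ we get $1/f_2\geq e^{3/\varepsilon}$. Moreover, if $1/f_j\geq t^3$ with $t\geq1/\varepsilon$, then $1/f_{j+1}\geq e^{ct^6}\geq e^{3t}$. By induction,
\begin{equation}\label{EqTower}
f_{k+1}\leq1/E^3.
\end{equation}

Between $B_k$ and $B_{k+1}$, the orbit follows a compact arc on which $F_0^3|\nabla W|^4$ is bounded below by a positive constant. It does so for time at least $1/\tau$. By \eqref{EqSafe}, the function $F$ drops by at least $c\lambda$ during this time. Since $F$ remains positive, $c\lambda\leq f_{k+1}$. For small $\varepsilon_0$, the second claim now follows from \eqref{EqTower}.

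At the exit of $B_{k+1}$ we have $W\geq c$ and $F_0=F/W\leq C\varepsilon$, so this point is not safe. Thus, after leaving $B_k$, the orbit reaches a first point where $W^2=F_0$. Up to that point $F$ decreases, by \eqref{EqSafe}. At that point
\[F_0^{3/2}=F\leq f_{k+1}\leq1/E^3,\]
which is the third claim.
\end{proof}

\subsection{Existence of the cycle}

\begin{Lemma}\label{LemExist}
For $0<\varepsilon\leq\varepsilon_0$, the field $X+\varepsilon Y$ has a closed orbit in $A$.
\end{Lemma}

\begin{proof}
The curves $F_1=0$ and $F_2=0$ are invariant. On the straight edge we have $\dot F_0=\varepsilon W^2>0$. On the curve $F=\eta$ we have $\dot F<0$, by \eqref{EqF} with $\varepsilon_0$ small compared to $\eta$. Hence $A$ is positively invariant, and orbits starting on the straight edge enter $A$ immediately.

Every orbit in $A$ leaves each box through the exit in finite time. At the exponential corners this is Lemma \ref{LemTime}. At the hyperbolic corners it follows from $\dot v\geq cv$ and the first part of Lemma \ref{LemEdge}.

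Let $\Sigma$ be the part of the exit of $B_{k+1}$ that lies in $A_\eta$. For small $\eta$ it is a compact interval, with one endpoint on the straight edge and the other on $F=\eta$. By Lemma \ref{LemEdge}, the orbit of each point of $\Sigma$ passes through all the boxes and returns to $\Sigma$. The return is transversal and avoids the endpoints. So the return map is a continuous map of $\Sigma$ into its interior, and it has a fixed point.
\end{proof}

\begin{proof}[Proof of Statement \ref{StFlat}]
By Lemmas \ref{LemExist} and \ref{LemDeep}, for $\lambda=0$ there is a hyperbolic limit cycle in the interior of $A$. It persists for small $\lambda$. The second assertion is the second claim of Lemma \ref{LemDeep}.
\end{proof}

\subsection{Sending the straight edge to infinity}

\begin{proof}[Proof of Statement \ref{StSize}]
On the half-plane $F_0>0$ use the coordinates
\[\xi=1/F_0,\qquad \zeta=y/F_0.\]
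Let $N=(N_1,N_2)$ be a field of degree at most $d=12m+6$, and put
\[\widetilde N_i=\xi^dN_i(x_0+1/\xi,\ \zeta/\xi).\]
These are polynomials of degree at most $d$. In the new coordinates, $\xi^{d-1}N$ is the field
\begin{equation}\label{EqProj}
\big(-\xi\widetilde N_1,\ \widetilde N_2-\zeta\widetilde N_1\big).
\end{equation}
It has degree at most $d+1$ and depends linearly on $N$.

Apply this to $X$ and $Y$, and multiply both results by a common positive integer to clear denominators. Call the resulting fields $U$ and $V$. On $\xi>0$, the field $\mu U+V$ is a positive multiple of the image of $X+\varepsilon Y$, where $\varepsilon=1/\mu$.

By Lemmas \ref{LemExist} and \ref{LemDeep}, for large $\mu$ it has a hyperbolic attracting limit cycle that contains a point with $\xi\geq\exp_k(\mu)^2$. The same cycle passes through the image of $B_1$, where $\xi\leq1$. Its diameter is therefore at least $\exp_k(\mu)^2-1\geq\exp_k(\mu)$.
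\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Take $m=\lfloor(n-7)/12\rfloor$. Then $k-1\geq4m^2\geq(n-18)^2/36$. For integers $\mu\geq1$, the coefficients of $\mu U+V$ are integers of modulus at most $C\mu$, where $C$ depends only on $m$. With $\mu=\lfloor B/C\rfloor$ and $B$ large, we obtain
\[R(n,B)\geq\exp_k(\mu)\geq\exp_{k-1}(B).\]
For the last assertion, choose $n$ with $k-1\geq h+2$ and let $B\to\infty$.
\end{proof}

\section{Statement \ref{StGrowth}}\label{SecGrowth}

We apply Section \ref{SecPolygon} to a polygon with two corners:
\[F_0=y,\quad F_1=1-x^2-y,\quad a_0=1,\quad a_1=(x+1)^2+y^2,\quad M=1.\]
The field $X$ of \eqref{EqX} has integer coefficients and degree five. The corner $(-1,0)$ is of exponential type, with $v=y$. The corner $(1,0)$ is hyperbolic, with $u=y$ and $(\ain,\aout)=(4,1)$. Here
\[K=2x(1-a_1)-|\nabla F|^2,\]
and we check that $K<0$ on $\partial D$.

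On the segment, $K=-2x^2(x+2)-(1-x^2)^2<0$. On the parabola,
\[a_1=(x+1)^2+(1-x^2)^2,\qquad |\nabla F|^2=(1-x^2)^2(1+4x^2).\]
For $0\leq x\leq1$ the inequality $K<0$ is immediate. For $x=-s$ with $0<s\leq1$, it follows from
\[2s(a_1-1)<2s(1-s)^2\leq(1+s)^2(1-s)^2\leq|\nabla F|^2.\]

Thus $X(F)\leq-\rho F$ on a thin collar $A_\eta$, for some $\rho>0$, and $A_\eta\cap\Omega$ is positively invariant. By Lemmas \ref{LemTime} and \ref{LemEdge}, and by \eqref{EqCorner} at the hyperbolic corner, each orbit in this set passes through the two boxes alternately, infinitely often.

Let $f_j$ be the value of $F$ at the $j$-th entrance into the box at $(-1,0)$. For small $\eta$, Lemma \ref{LemTime} gives
\[1/f_{j+1}\geq\exp(c/f_j^2)\geq\exp(1/f_j).\]
At that entrance $F=\delta y$. Hence $1/y=\delta/f_j\geq\exp_{j-2}(1)$ for all large $j$.

Now use the coordinates $\xi=1/y$, $\zeta=x/y$, and multiply $X$ by $\xi^4$. As in \eqref{EqProj}, we obtain
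\[\big(-\xi\widetilde X_2,\ \widetilde X_1-\zeta\widetilde X_2\big),\qquad \widetilde X_i=\xi^5X_i(\zeta/\xi,1/\xi).\]
This field has integer coefficients. Its degree is at most five, because $X_2$ is divisible by $y$ and so $\deg\widetilde X_2\leq4$. If $\theta$ is the time of $X$, then the new time is $t=\int y^4\,d\theta$.

We claim that each turn takes a new time between two positive constants. The lower bound comes from the passage along the parabola between the boxes, where $y$ is bounded below. For the upper bound there are three contributions.
\begin{enumerate}
\item Outside the boxes, the time $\theta$ is bounded by Lemma \ref{LemEdge}.
\item In the hyperbolic box, $y=u$ decays exponentially in $\theta$.
\item In the exponential box, $y=v$, and Lemma \ref{LemTime} bounds $\int v^4\,d\theta$.
\end{enumerate}

The lower bound shows that the solution exists for all $t\geq0$. The upper bound shows that the $j$-th entrance occurs by time $Cj$, and at that moment $\xi\geq\exp_{j-2}(1)$ if $j$ is large. This proves Statement \ref{StGrowth} for all initial conditions in the image of the interior of $A_\eta$. \qed

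\section{Bibliography}

\begingroup
\renewcommand{\section}[2]{}
\begin{thebibliography}{99}

\bibitem{BBV} N.~M. Basu, S.~N. Bose and T.~Vijayaraghavan, A simple example for a theorem of Vijayaraghavan, \emph{J. London Math. Soc.} 12 (1937), 250--252.

\bibitem{Borel} \'E. Borel, M\'emoire sur les s\'eries divergentes, \emph{Ann. Sci. \'Ecole Norm. Sup.} (3) 16 (1899), 9--131.

\bibitem{CLPZ} C.~Christopher, J.~Llibre, C.~Pantazi and X.~Zhang, Darboux integrability and invariant algebraic curves for planar polynomial systems, \emph{J. Phys. A} 35 (2002), 2457--2476.

\bibitem{Dulac} H.~Dulac, Sur les cycles limites, \emph{Bull. Soc. Math. France} 51 (1923), 45--188.

\bibitem{Ecalle} J.~\'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.

\bibitem{Ily85} Yu.~S. Ilyashenko, Dulac's memoir ``On limit cycles'' and related problems of the local theory of differential equations, \emph{Russian Math. Surveys} 40:6 (1985), 1--49.

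\bibitem{Ily91} Yu.~S. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Transl. Math. Monogr. 94, Amer. Math. Soc., 1991.

\bibitem{IP} Yu.~Ilyashenko and A.~Panov, Some upper estimates of the number of limit cycles of planar vector fields with applications to Li\'enard equations, \emph{Moscow Math. J.} 1 (2001), 583--599.

\bibitem{Lundberg} E.~Lundberg, A quartic lower bound for the Hilbert number, arXiv:2612.01169.

\bibitem{OpenAI} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Shi} S.~Shi, A concrete example of the existence of four limit cycles for plane quadratic systems, \emph{Sci. Sinica} 23 (1980), 153--158.

\bibitem{Yeung} M.~Yeung, On the monograph ``Finiteness Theorems for limit cycles'' and a special case of alternant cycles, arXiv:2402.12506.

\bibitem{YeungLevels} M.~Yeung, Natural levels in return maps of elementary polycycles, arXiv:2409.13630.

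\end{thebibliography}
\endgroup

\end{document}
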